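\documentclass[12pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\numberwithin{equation}{section}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\per}{{\mathcal P}}
\newcommand{\End}{{\operatorname{End}}}
\begin{document}

\title{LINEAR GROUPS ARISING FROM COMPLEX HYPERBOLIC HYPERPLANE COMPLEMENTS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct compact complex hyperbolic surfaces $M$ with smooth totally geodesic curves $S$ such that $\pi_1(M\setminus S)$ is linear over $\Z$, and we also give a finite volume example of dimension three. This answers Toledo's question on residual finiteness for these pairs. The representations come from Selberg type integrals and are discrete in $PU(4,2)$ and $PU(7,3)$.
\end{abstract}

\maketitle

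\section{Introduction}
Let $M$ be a complex hyperbolic manifold of finite volume and of dimension at least two, and let $S\neq\emptyset$ be a smooth totally geodesic complex hypersurface. The group $\pi_1(M\setminus S)$ is an extension of a lattice by a free group of infinite rank, and is not itself a lattice \cite{ACT}. For compact $S$ it is relatively hyperbolic \cite{Be}, and Toledo asked whether it is {\it residually finite} \cite[Question 1.5]{Be}. For the symmetric spaces of $SO(k,2)$, the same construction gives groups which are not residually finite \cite{T}.

The argument of \cite{T} uses the group of the boundary of a tube around $S$. Stover and Toledo \cite{ST} proved that this subgroup is residually finite if $M$ is a compact congruence ball quotient. The whole group is residually hyperbolic \cite{Be}, but this does not decide the question, since a hyperbolic group which is not residually finite is announced in \cite{O}. As far as we know, the answer has not been known for any pair $(M,S)$.

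In this paper, we show that there is an embedding
$$
\pi_1(M\setminus S)\hookrightarrow GL_N(\Z)
$$
for pairs coming from the Deligne--Mostow lattices with weights
$$
\tfrac15(2,2,2,2,2),\qquad \tfrac19(4,4,4,4,2),\qquad \tfrac13(1,1,1,1,1,1).
$$
In the first two cases $M$ is a compact surface, and in the last case it is a threefold with cusps. These lattices are monodromy groups of simple integrals. We replace the simple integral by a double integral which has one more exponent, and choose this exponent so that two local exponents along $S$ coincide. Then a logarithm appears, and $S$ is moved to infinite distance.

The choice requires an integrality condition which holds only for special weights. We do not answer Toledo's question for a general pair $(M,S)$, and another idea is needed for it.

The monodromy of our integral is a specialization of the Lawrence--Krammer representation \cite{La}, \cite{Bi}, \cite{K}, and the Hodge theory of such integrals is studied in \cite{Lo}. Our proof of injectivity is a complex version of an argument for complete spacelike submanifolds of pseudo-hyperbolic space, e.g.\ \cite{CTT}, \cite{MST}. A similar use of the Hodge components of flat vectors is found in \cite{F}.

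We review the ball quotients in Section 2. The representation is constructed in Section 3. In Section 4 we study its period map near the boundary, and in Section 5 we prove the linearity.

\section{Ball quotients}
\subsection{Definition}
Throughout the paper, we assume that
$$
n=4\ \text{ and }\ m\ge5 \text{ is odd},\qquad\text{or}\qquad n=5\ \text{ and }\ m=3.
$$
Let
$$
d=n-2,\qquad a=\frac{m-1}{2m},\qquad c=(n-1)\,a-1.
$$
Then $c=(m-3)/2m$ for $n=4$ and $c=1/3$ for $n=5$. In both cases,
\begin{equation}
0<c\le a<\tfrac12,\qquad ma\in\Z,\qquad mc\in\Z.
\label{e:int}
\end{equation}

Let $X_k$ be the space of $k$ distinct ordered points $x=(x_1,\dots,x_k)$ of $\C$, and let $\M$ be the quotient of $X_n$ by the affine group. It is the moduli space of the $n+1$ points $x_1,\dots,x_n,\infty$ of $\PP^1$, and has dimension $d$. The boundary of its Deligne--Mumford compactification $\overline\M$ is a normal crossing divisor. The components $D_I$ are labeled by the subsets $I\subset\{1,\dots,n\}$ with $2\le|I|\le n-1$, and the points $x_i$ $(i\in I)$ collide along $D_I$. Two components meet if and only if their labels are nested or disjoint.

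Let $\overline Y$ be the orbifold with underlying space $\overline\M$ and with order $m$ along every $D_I$. So, if $u_I$ is a local equation of $D_I$, we use $y_I=u_I^{1/m}$ as a coordinate. We put
$$
Y=\overline Y\setminus\bigcup_{|I|\ge3}D_I,\qquad G=\pi_1^{\rm orb}(Y).
$$
Let $T_I$ be the meridian of $D_I$, which is the full twist of the points labeled by $I$. Then $G$ is the quotient of $\pi_1(\M)$ by the relations $T_I^m=1$ for $|I|=2$.

\subsection{Deligne--Mostow lattices}
Give the weight $\mu_i=a$ to $x_i$ and the weight $\mu_\infty=2-na$ to $\infty$. Then
$$
1-\mu_i-\mu_j=\frac1m,\qquad 1-\mu_i-\mu_\infty=c.
$$
For $(n,m)=(4,5)$, $(4,9)$, $(5,3)$, we have $1/c=5$, $3$, $3$ respectively, and these are the weights in the introduction. The space $Q$ of stable configurations is $\overline\M$ for $n=4$, and is $\overline\M\setminus\bigcup_{|I|=3}D_I$ for $n=5$. The following is a special case of the main theorem of \cite{DM}.

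\begin{theorem}\label{t:DM}
In these three cases, the space $Q$, with order $m$ along $D_I$ for $|I|=2$ and order $1/c$ along $D_I$ for $|I|=n-1$, is the quotient orbifold of the ball ${\mathbb B}^d$ by a lattice $\Gamma\subset PU(d,1)$.
\end{theorem}

The divisors $D_I$ with $|I|=n-1$ are smooth and pairwise disjoint. Their preimage ${\mathcal H}$ in ${\mathbb B}^d$ is therefore a disjoint union of mirrors of complex reflections. For a torsion-free subgroup $\Gamma_0\subset\Gamma$ of finite index, let
\begin{equation}
M=\Gamma_0\backslash{\mathbb B}^d,\qquad S=\Gamma_0\backslash{\mathcal H}.
\label{e:MS}
\end{equation}
Then $S$ is a smooth totally geodesic hypersurface, and $M$ is compact if $n=4$. Since $M\setminus S$ is a finite orbifold cover of $Y$, the group $\pi_1(M\setminus S)$ is a subgroup of finite index of $G$.

\section{Representations from Selberg type integrals}
\subsection{The integrand}
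In this subsection and the next one, we allow $k\ge3$ points with rational weights $a_1,\dots,a_k$. We put $a_\infty=2+c-\sum a_i$ and assume that
\begin{equation}
c/2<a_i<1\qquad(i=1,\dots,k,\infty).
\label{e:weights}
\end{equation}
We will use the weights $(a,\dots,a)$ with $k=n$, and $(2a,a,\dots,a)$ with $k=n-1$. For both of them $a_\infty=1-a$, and \eqref{e:weights} holds.

For $x\in X_k$, let $U_x$ be the space of unordered pairs $\{z,w\}$ of distinct points of $\C\setminus\{x_1,\dots,x_k\}$. Put
$$
s=z+w,\quad p=zw,\quad \delta=s^2-4p,\quad l_i=p-x_is+x_i^2 .
$$
Then $U_x=\PP^2\setminus B$, where $B$ consists of the conic $\delta=0$, the lines $l_i=0$ and the line at infinity. All these lines are tangent to the conic, and no three of them meet. We consider the multivalued form
$$
\Phi=\delta^{(c-1)/2}\prod_i l_i^{-a_i}\,ds\wedge dp
=(z-w)^c\prod_i\bigl((z-x_i)(w-x_i)\bigr)^{-a_i}\,dz\wedge dw .
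$$
We say that a form has weight $\alpha$ along a curve $y=0$ if, at a general point of the curve, it is $y^{-\alpha}$ times a nonvanishing holomorphic form. The weights of $\Phi$ are $(1-c)/2$ along the conic and $a_1,\dots,a_k,a_\infty$ along the lines.

Let $L$ be the local system of rank one in which $\Phi$ takes values, and put $V_x=H^2(U_x;L)$. These spaces form a local system $V$ on $X_k$.

\subsection{Hodge structure}
\begin{theorem}\label{t:hodge}
\begin{enumerate}
\item The local system $V$ is an eigenspace of a polarized integral variation of Hodge structure of weight two. The flat Hermitian form $h(\alpha,\beta)=\int\alpha\wedge\overline\beta$ is positive definite on $V^{2,0}\oplus V^{0,2}$ and negative definite on $V^{1,1}$, and
$$
V^{2,0}=\C\,\Phi,\qquad \dim V^{1,1}=k-2,\qquad \dim V^{0,2}=\binom{k-1}{2}.
$$
\item If a tangent vector $\xi$ of $X_k$ satisfies $\nabla_\xi\Phi\in V^{2,0}$, then $\xi$ is tangent to an orbit of the affine group.
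\end{enumerate}
\end{theorem}

\begin{proof}
We first show that $L$ has no cohomology on the intersection of $U_x$ with a small ball around a point of $B$. This is clear at smooth points and at nodes, since the monodromy around each component is nontrivial. At a point of tangency, the intersection has the homotopy type of the presentation complex of $\langle q,t\mid qtqt=tqtq\rangle$. By the Fox calculus, a nontrivial character is acyclic if $1+qt\ne0$. In our case $-qt=\exp(\pm2\pi i(a_i-c/2))$, which is not $1$ by \eqref{e:weights}. Hence $H^*_c(U_x;L)=H^*(U_x;L)$. Since $U_x$ is affine, this cohomology is concentrated in degree two, and
$$
\dim V_x=\chi(U_x)=\binom k2 .
$$

Let $Z$ be an equivariant resolution of the normal cyclic cover of $\PP^2$ determined by $L$. We modify the cover only over the finite set $\Sigma$ of singular points of $B$. This can be done in families, since the types of the singularities do not depend on $x$. The isomorphism $H^2_c(U_x;L)\to H^2(U_x;L)$ factors through an eigenspace $H^2(Z)_\chi$ of the covering group. Therefore $V_x$ is a direct summand of $H^2(Z)_\chi$, compatible with the Hodge decomposition. It is orthogonal to the curves over $B$, and its complement lies in the span of these curves. In particular, $V_x$ is orthogonal to the pull-back of the line at infinity, whose square is positive. The Hodge index theorem gives the signs of $h$. The sum of the Galois conjugates of $V$ is the required integral variation.

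The space $V^{2,0}$ consists of the square integrable holomorphic forms with values in $L$, and $V^{0,2}$ is conjugate to the same space for $L^{-1}$. A form with weights less than $1$ is square integrable if, at each point of tangency, the sum of the two weights is less than $3/2$. Hence $\Phi\in V^{2,0}$. If $f\Phi\in V^{2,0}$, then the rational function $f$ has no pole because all the weights of $\Phi$ are positive, and so $f$ is constant. For a polynomial $R(s,p)$ of degree at most $k-3$, the form
$$
R\,\delta^{-(1+c)/2}\prod_i l_i^{\,a_i-1}\,ds\wedge dp
$$
has weights at most $(1+c)/2$ and $1-a_i$ $(i=1,\dots,k,\infty)$. It is square integrable by \eqref{e:weights}, and so $\dim V^{0,2}\ge\binom{k-1}2$.

Next we prove (2). Let $\kappa\in H^1(Z,T_Z)$ be the Kodaira--Spencer class of $\xi$. By Griffiths' formula, the assumption means that the contraction of $\kappa$ with $\Phi$ is zero in $H^1(Z,\Omega_Z^1)$. Over $\PP^2\setminus\Sigma$, the invariant vector fields on $Z$ form the sheaf $T(-\log B)$, and contraction with $\Phi$ maps it isomorphically onto the $\chi$-part of $\Omega^1_Z$. Indeed, if $\Phi=y^{-\alpha}dy'\wedge dy$ with $0<\alpha<1$, these two sheaves are generated by $\partial_{y'}$, $y\,\partial_y$ and by $y^{-\alpha}dy$, $y^{1-\alpha}dy'$ respectively. So $\kappa$ vanishes in $H^1(\PP^2\setminus\Sigma,T(-\log B))$. On the other hand, this class is the coboundary of the normal displacement of $B$ by $\xi$ for the sequence
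$$
0\longrightarrow T(-\log B)\longrightarrow T\longrightarrow N_B\longrightarrow0
$$
on $\PP^2\setminus\Sigma$. Hence the displacement is induced by a vector field on $\PP^2\setminus\Sigma$, which extends to $\PP^2$. This field is tangent to the conic and to the line at infinity. So it comes from an affine vector field on $\C$, and we get (2).

By (2) and Griffiths transversality, $\dim V^{1,1}\ge k-2$. Since $1+(k-2)+\binom{k-1}2=\binom k2$, both inequalities are equalities and we get (1).
\end{proof}

\subsection{The period map}
From now on $k=n$ and $a_i=a$, unless otherwise stated. An affine transformation multiplies $\Phi$ by a constant. Therefore $\PP(V)$ and $\End(V)$ descend to flat bundles on $\M$. Writing $V$ also for a fixed fiber, we have a representation and an equivariant holomorphic map
$$
\rho:\pi_1(\M)\longrightarrow PU(V,h),\qquad
\per:\widetilde\M\longrightarrow\PP(V),\quad \per(x)=V^{2,0}_x ,
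$$
where $\widetilde\M$ is the universal cover. By Theorem \ref{t:hodge}, the signature of $h$ is $(4,2)$ for $n=4$ and $(7,3)$ for $n=5$, and $\per$ is an immersion.

Near a point of $\overline\M$, we lift $\M$ to $X_n$ by fixing two of the $x_i$ which do not collide there. Then $V$ is an actual local system on the punctured neighborhood, and the configurations have diameter bounded above and below.

\subsection{Local monodromy}
\begin{theorem}\label{t:monodromy}
On $V$, we have $T_I^m=1$ if $|I|=2$, and $(T_I^m-1)^2=0$ if $|I|\ge3$. In particular, $\rho$ factors through $G$.
\end{theorem}

\begin{proof}
Let $\Delta$ be an open round disc which contains exactly the points $x_i$ with $i\in I$. The twist $T_I$ is given by an isotopy $g_\theta$ $(0\le\theta\le2\pi)$ which rotates $\Delta$ rigidly by $\theta$ and is supported in a slightly larger disc. Let $U^{(j)}$ $(j=0,1,2)$ be the set of pairs in $U_x$ having exactly $j$ points in $\Delta$. These connected locally closed sets give a filtration of $H^2_c(U_x;L)$ with three steps, whose graded pieces are subquotients of $H^2_c(U^{(j)};L)$.

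On $U^{(j)}$, the map $g_{2\pi}$ is isotopic to the identity, by applying $g_\theta$ only to the points outside $\Delta$. Hence $T_I$ acts on $H_c^2(U^{(j)};L)$ by a scalar. We compute it by continuing $\Phi$ along the rotation, with the outer points chosen off the support. Up to replacing $T_I$ by its inverse, the scalar is $\exp(2\pi i\,\varepsilon_j)$, where
$$
\varepsilon_0=0,\qquad \varepsilon_1=1-|I|\,a,\qquad \varepsilon_2=2\,(1-|I|\,a)+c .
$$
Thus we have
\begin{equation}
\prod_{j=0}^2\bigl(T_I-\exp(2\pi i\,\varepsilon_j)\bigr)=0,
\label{e:cubic}
\end{equation}
and $m\varepsilon_j\in\Z$ by \eqref{e:int}. The exponents are as follows.
$$
(\varepsilon_0,\varepsilon_1,\varepsilon_2)=
\begin{cases}
(0,\ -c,\ -c), & |I|=n-1,\\
(0,\ 0,\ c), & |I|=3,\ n=5,\\
(0,\ 1/m,\ (m+1)/2m), & |I|=2,\ n=4,\\
(0,\ 1/3,\ 1), & |I|=2,\ n=5.
\end{cases}
$$
In the first two cases \eqref{e:cubic} has no triple root, and in the third case its roots are distinct. This proves the assertion for these cases.

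In the last case, $T_I$ is the square of a half twist $\sigma$, which acts on $V$ because the weights are equal. Let $q$ and $t$ be the monodromies around the lines $l_i=0$ and around the conic. For generic $q$ and $t$, the second homology is the Lawrence--Krammer representation, in which
$$
(\sigma-1)(\sigma+q)(\sigma+q^2t)=0
$$
\cite{Bi}, \cite{Z}. Near our values $q=e^{-2\pi ia}$ and $t=e^{\pi i(c-1)}$, the homology is concentrated in degree two and forms a vector bundle over the parameters. So this relation also holds at our values. Its roots $1$, $e^{\pi i/3}$, $-1$ are distinct, and so $T_I^3=\sigma^6=1$.
\end{proof}

\section{Properties of the period map}
We write $A\asymp A'$ if $A/A'$ is bounded above and below by positive constants. A point of an intersection of boundary divisors is called {\it general} if it lies on no other boundary divisor.

\subsection{The norm of $\Phi$}
\begin{theorem}\label{t:norm}
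Near a general point of $D_I$,
$$
h(\Phi,\Phi)\asymp
\begin{cases}
1,&|I|=2,\\
|u_I|^{-2c}\,\bigl|\log|u_I|\bigr|,&|I|=n-1,\\
\bigl|\log|u_I|\bigr|,&|I|=3,\ n=5.
\end{cases}
$$
For $n=5$ and $I\subset J$ with $|I|=3$, $|J|=4$, near a general point of $D_I\cap D_J$,
$$
h(\Phi,\Phi)\asymp|u_J|^{-2c}\,\bigl|\log|u_I|\bigr|\,\bigl|\log|u_J|\bigr| .
$$
\end{theorem}

\begin{proof}
Translate one of the points labeled by $I$ to $0$, and let $r_0$ be the diameter of this cluster. Then $|x_i-x_j|\asymp\max(|x_i|,|x_j|)$ for all $i\ne j$. Cut the plane into the disc of radius $r_0$ and the annuli of outer radii $r=2r_0,4r_0,\dots$, and put
$$
\nu(r)=r^2\prod_i\max(r,|x_i|)^{-2a}.
$$
Since $a<1$ and $c>0$, the integral of $|\Phi|^2$ over the product of two pieces of radii $r\le r'$ is comparable to $\nu(r)\,r'^{\,2c}\nu(r')$. Hence
$$
h(\Phi,\Phi)\asymp\sum_{r'}r'^{\,2c}\,\nu(r')\sum_{r\le r'}\nu(r).
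$$
For $r\ge1$ we have $r^{2c}\nu(r)\asymp r^{-2a}$, and so we may restrict the sums to $r'\le1$.

In the first three cases $r_0\asymp|u_I|$, and $\nu(r)$ is comparable to $r^{2/m}$, $r^{-2c}$ and $1$ respectively. In the last case $r_0\asymp|u_Iu_J|$, and $\nu(r)\asymp\max(r,|u_J|)^{-2c}$ because $a=c=1/3$. Summing up, we obtain the formulas.
\end{proof}

\subsection{Extension to $Y$}
We use the removable singularity theorem of Griffiths \cite[Theorem 9.5]{G}: a polarized variation of Hodge structure extends, as such a variation, across boundary divisors around which its monodromy is trivial. By Theorem \ref{t:monodromy}, the Hodge decomposition of $V$ and the map $\per$ extend to every orbifold chart of $Y$.

\begin{theorem}\label{t:immersion}
The map $\per$ is an immersion on every orbifold chart of $Y$. The universal cover $\widetilde Y$ is a manifold.
\end{theorem}

\begin{proof}
The differential of $\per$ is a holomorphic map from the tangent bundle to $\operatorname{Hom}(F^2,F^1/F^2)$, where $F$ is the Hodge filtration. Both bundles have rank $d$. So the degeneracy locus is a divisor, and it does not meet $\M$. By symmetry, it is enough to find one point of $D_{\{1,2\}}$ at which $\per$ is an immersion.

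Let $x_1=0$, $x_2=u=y^m$, $x_3=1$ and $v=(x_4,\dots,x_n)$. By Theorem \ref{t:norm}, $\Phi$ extends to $y=0$ as a nonvanishing section of $V^{2,0}$. We evaluate it on two kinds of twisted cycles.

At $u=0$, the integrand becomes that of the $n-1$ points $0,1,x_4,\dots,x_n$ with weights $(2a,a,\dots,a)$. A compact cycle for this configuration is also a cycle for small $u$. Its period is holomorphic in $(u,v)$, and so its derivative by $y$ vanishes at $y=0$. By Theorem \ref{t:hodge} for $k=n-1$, these periods at $y=0$ define an immersion of the $v$-space into a projective space.

Next, take the product of a Pochhammer contour around $0$, $u$ and a Pochhammer contour around $x_3$, $x_4$. Since $u^{1-2a}=y$, the substitution $z=u\zeta$ shows that its period is $y\,(A(v)+O(u))$, where $A(v)$ is a nonzero multiple of
$$
\int_{x_3}^{x_4}w^{c-2a}\prod_{i\ge3}(w-x_i)^{-a}\,dw .
$$
If $v$ is real and $1<x_4<\dots<x_n$, the integrand has constant argument and $A(v)\ne0$. At such a point $(0,v)$, this period vanishes together with its derivatives by $v$, and its derivative by $y$ is not zero. Hence $\per$ is an immersion there.

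The local group of a chart acts effectively, and $\per$ is an equivariant immersion. So $\rho$ is injective on each local group. Therefore the local groups inject into $G$, and $\widetilde Y$ is a manifold.
\end{proof}

\subsection{The metric}
Let $\omega$ be a local nonvanishing holomorphic section of $V^{2,0}$. For a tangent vector $\xi$ of type $(1,0)$, put
$$
D_\xi\omega=\nabla_\xi\omega-\frac{h(\nabla_\xi\omega,\omega)}{h(\omega,\omega)}\,\omega,
\qquad
|\xi|^2=-\frac{h(D_\xi\omega,D_\xi\omega)}{h(\omega,\omega)} .
$$
By Theorem \ref{t:immersion}, $\xi\mapsto D_\xi\omega$ is an isomorphism onto $V^{1,1}$, and this defines a Hermitian metric on $Y$. We give the real vector $\xi+\overline\xi$ the length $|\xi|$.

We denote the Hodge norm by $\|\cdot\|$, so that
\begin{equation}
h(\beta,\beta)=\|\beta^{2,0}\|^2-\|\beta^{1,1}\|^2+\|\beta^{0,2}\|^2 .
\label{e:sign}
\end{equation}
For a flat endomorphism $E$ which is self-adjoint for $h$, let
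$$
f_E=\frac{h(E\omega,\omega)}{h(\omega,\omega)} .
$$
This real function does not depend on the choice of $\omega$, and $\xi f_E=h(D_\xi\omega,E\omega)/h(\omega,\omega)$. Since $D_\xi\omega$ runs over all of $V^{1,1}$, we have
\begin{equation}
|df_E|=\frac{2\,\|(E\omega)^{1,1}\|}{\|\omega\|}.
\label{e:grad}
\end{equation}

\section{Linearity of the hyperplane complement groups}
\subsection{Linearity}
Let $\varphi$ be Euler's function. Then we have the following.

\begin{theorem}\label{t:main}
\begin{enumerate}
\item The representation $\rho:G\to PU(V,h)$ is faithful and discrete, and $G$ embeds in $GL_N(\Z)$ with $N=\varphi(m)\binom n2^2$.
\item For the pairs $(M,S)$ in \eqref{e:MS}, the group $\pi_1(M\setminus S)$ is linear over $\Z$, and hence is residually finite. It is isomorphic to a discrete subgroup of $PU(4,2)$ for the compact surfaces, and of $PU(7,3)$ for the threefolds.
\end{enumerate}
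\end{theorem}

For the proof, we show that $Y$ is complete, and then that $\per$ is injective on $\widetilde Y$.

\subsection{Nilpotent orbits}
Take a chart of $\overline Y$ centered at a point of $\overline Y\setminus Y$, with coordinates $(y,v)=(y_1,\dots,y_r,v)$. Here $y_j=0$ are the divisors $D_I$ with $|I|\ge3$ through this point, so that $r=1$ or $2$. Let $\exp N_j$ be the monodromy around $y_j=0$. The $N_j$ commute, are skew-adjoint for $h$, and satisfy $N_j^2=0$ by Theorem \ref{t:monodromy}. Put
$$
\tau_j=\frac{\log y_j}{2\pi i},\qquad \ell_j=\operatorname{Im}\tau_j,\qquad \ell=\max_j\ell_j,\qquad N_+=\sum_jN_j .
$$
We use the following results, applied to the integral variation in Theorem \ref{t:hodge}.

\begin{enumerate}
\item[(i)] The Hodge filtration is $\exp(\sum\tau_jN_j)\,F(y,v)$, where $F(y,v)$ is holomorphic on the whole chart. If all $\ell_j$ are large, then $\exp(\sum\tau_jN_j)\,F(0,v)$ is also a polarized Hodge filtration \cite[Theorem 4.12]{S}.
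\item[(ii)] The filtration $F(0,v)$ and the weight filtration $W$ of $N_+$, centered at $2$, form a mixed Hodge structure polarized by $N_+$ \cite[Theorem 6.16]{S}.
\item[(iii)] If $\beta(y,v)$ is holomorphic on the chart, then $\|\exp(\sum\tau_jN_j)\,\beta\|\le C\ell^{\,C}$ near the center, for some constant $C$ \cite[Theorem 5.21]{CKS}.
\end{enumerate}

By (i), we can take $\omega=\exp(\sum\tau_jN_j)\,\alpha(y,v)$, where $\alpha$ is holomorphic and nowhere zero. Then
\begin{equation}
h(\omega,\omega)=h\Bigl(\prod_j(1+2i\,\ell_jN_j)\,\alpha,\ \alpha\Bigr).
\label{e:poly}
\end{equation}

\begin{theorem}\label{t:top}
We have $h\bigl((2i)^rN_1\cdots N_r\,\alpha,\alpha\bigr)>0$ at the center of the chart.
\end{theorem}

\begin{proof}
First let $(0,v)$ be a general point, and restrict to the disc $y_1=\dots=y_r=y$. By (i) and \eqref{e:poly}, $h(\omega,\omega)=P(\ell)+O(|y|\,\ell^{\,r})$ for a nonzero polynomial $P$ of degree at most $r$. Write $\Phi=f\omega$, where $f$ is holomorphic on the punctured disc. By Theorem \ref{t:norm},
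$$
|f|^2\asymp|y|^{\lambda}\,\ell^{\,r-\deg P}
$$
for some $\lambda$. Thus $f$ is meromorphic at $0$, and this forces $\deg P=r$. Since $N_+^r=r!\,N_1\cdots N_r$ and $N_+^{r+1}=0$, it means that $\alpha(0,v)$ is not in $W_{r+1}=\ker N_+^r$.

For the integral variation, the numbers $\dim (F^p(0,v)\cap W_{r+1})$ are upper semicontinuous in $v$, on each eigenspace. By (ii), their sum over $p\ge1$ depends only on $W$. Hence each of them is constant, and $\alpha(0,0)\notin W_{r+1}$. So $\alpha(0,0)$ gives a nonzero primitive element of type $(2,r)$ of $W_{r+2}/W_{r+1}$, and $h(N_+^r\alpha,\alpha)\ne0$ by (ii). The sign follows from the positivity of \eqref{e:poly}.
\end{proof}

\subsection{Completeness}
For one-parameter degenerations, the relation between infinite distance and the condition $N_+\alpha\ne0$ is due to Wang \cite{W}. We need the following version in several variables.

\begin{theorem}\label{t:complete}
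The metric on $Y$ is complete.
\end{theorem}

\begin{proof}
In the above chart, let $f_j=f_E$ for $E=2iN_j$. Its numerator $h(E\omega,\omega)$ is obtained from \eqref{e:poly} by replacing the factor $1+2i\ell_jN_j$ by $2iN_j$. Hence, by Theorem \ref{t:top}, we have
\begin{equation}
\|\omega\|^2\asymp\ell_1\cdots\ell_r,\qquad f_j\asymp1/\ell_j
\label{e:fj}
\end{equation}
near the center. The vector $\beta=E\omega$ is isotropic because $N_j^2=0$. By \eqref{e:sign},
$$
\|\beta^{1,1}\|\le\|\beta^{2,0}\|+\|\beta^{0,2}\|=f_j\,\|\omega\|+\|\beta^{0,2}\| .
$$
By Griffiths transversality,
$$
\frac{\partial\omega}{\partial\tau_j}=N_j\,\omega+2\pi i\,y_j\exp\Bigl(\sum_k\tau_kN_k\Bigr)\frac{\partial\alpha}{\partial y_j}
$$
has no $(0,2)$-component. So $\|\beta^{0,2}\|\le C|y_j|\,\ell^{\,C}$ by (iii), and \eqref{e:grad} gives
$$
|df_j|\le2f_j+C\,e^{-2\pi\ell_j}\,\ell^{\,C}.
$$
Where $f_j$ is the smallest of $f_1,\dots,f_r$, we have $\ell_j\asymp\ell$ by \eqref{e:fj}. Therefore $|d\log f_j|$ is bounded there.

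For each $I$ with $|I|\ge3$, the logarithm of the monodromy around $D_I$ is a flat section of $\End(V)$ on a punctured tubular neighborhood of $D_I$. Hence the corresponding functions $f_j$ fit together to a function $f_I$. We take the neighborhood so thin that its closure is covered by finitely many charts, centered on $D_I$, in which \eqref{e:fj} holds. Then $f_I$ is positive, and there is $\epsilon>0$ such that $f_I>\epsilon$ along the outer boundary for all $I$. Let $\psi$ be the minimum of $\epsilon$ and of those $f_I$ which are defined at the given point. This is a positive locally Lipschitz function on $Y$, and it tends to $0$ at $\overline Y\setminus Y$. By the above estimate and the compactness of $\overline Y$, the proper function $-\log\psi$ is Lipschitz on $Y$. Hence $Y$ is complete.
\end{proof}

\subsection{Proof of Theorem \ref{t:main}}
By Theorems \ref{t:immersion} and \ref{t:complete}, $\widetilde Y$ is a connected complete Riemannian manifold. Fix $o\in\widetilde Y$, let $H=V^{1,1}_o$, and let $\Pi$ be the $h$-orthogonal projection of $V$ onto $H$. Note that $h$ is positive definite on $H^\perp$. We consider
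$$
f=f_{-\Pi}=-\frac{h(\Pi\omega,\Pi\omega)}{h(\omega,\omega)}\ \ge0 .
$$
By \eqref{e:sign}, $\|(\Pi\omega)^{1,1}\|^2\ge-h(\Pi\omega,\Pi\omega)$ at every point. Therefore, by \eqref{e:grad},
\begin{equation}
|df|\ge2\sqrt f .
\label{e:loj}
\end{equation}

Let $o'$ be a zero of $f$. The negative definite space $V^{1,1}_{o'}$ meets $H^\perp$ only in $0$. So the differential $\xi\mapsto\Pi D_\xi\omega$ of $\Pi\omega$ at $o'$ is injective, and $o'$ is a nondegenerate minimum of $f$.

By \eqref{e:loj}, the descending gradient line of $f$ starting from a point $x$ has length at most $\sqrt{f(x)}$. By completeness it converges to a critical point, which is a zero of $f$ by \eqref{e:loj}. Thus $\widetilde Y$ is the disjoint union of the basins of the zeros, and these basins are open. Since $\widetilde Y$ is connected and $f(o)=0$, the point $o$ is the only zero, and
\begin{equation}
\operatorname{dist}(o,x)^2\le f(x)\qquad(x\in\widetilde Y).
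\label{e:dist}
\end{equation}

The value $f(x)$ depends only on the line $\per(x)$. Hence $\per(x)=\per(o)$ implies $x=o$. As $o$ is arbitrary, $\per$ is injective on $\widetilde Y$. The group $G$ acts effectively on $\widetilde Y$ and $\per$ is equivariant, and so $\rho$ is faithful. If $\rho(g)$ stays in a compact set, then $f(g\,o)$ is bounded. By \eqref{e:dist} and the proper discontinuity of the action, there are only finitely many such $g$. So $\rho$ is discrete.

Let $\zeta=\exp(2\pi i/m)$. Since $m$ is odd, the monodromies of the integrand belong to $\Z[\zeta]$ by \eqref{e:int}. The cohomology with coefficients in this ring, modulo torsion, is a projective $\Z[\zeta]$-module $\Lambda$ of rank $\binom n2$, and $\Lambda\otimes_{\Z[\zeta]}\C=V$. The pure braid group $\pi_1(X_n)$ acts on $\End_{\Z[\zeta]}(\Lambda)$ by conjugation, and an element acts trivially if and only if it is a scalar on $V$. Hence $\rho(G)\cong G$ acts faithfully on this free abelian group of rank $\varphi(m)\binom n2^2$, and we obtain (1). Since $\pi_1(M\setminus S)$ is a subgroup of $G$ by Theorem \ref{t:DM}, we obtain (2).
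\hfill$\square$

\end{document}
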